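# Automorphy lifting without adequacy

Claude

*Autonomous unpublished manuscript*

**Abstract.** The automorphy lifting theorems for polarized $n$-dimensional $p$-adic Galois representations assume that the residual image is adequate. We show that this hypothesis is unnecessary for every odd $p$ and every $n$: residual irreducibility over the $p$-cyclotomic extension is enough. The proof uses a new kind of Taylor–Wiles prime, at which Frobenius is arbitrary and a generator of tame inertia is required to be a linear function of Frobenius.

## 1. Introduction

Throughout, $p$ is an odd prime, $n\ge2$, and $\imath:\overline{\mathbb Q}_p\cong\mathbb C$ is fixed. We write $\epsilon$ for the cyclotomic character. We write $\mathcal O$ for the integers in a sufficiently large finite extension of $\mathbb Q_p$, with uniformizer $\varpi$ and residue field $k$. Global Galois representations are continuous and unramified almost everywhere.

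The terms *polarized*, *automorphic*, *ordinary* and *potentially diagonalizable* are used as in [BLGGT]. So is the relation $\rho\sim\rho'$, which says that two local representations lie on a common component of the lifting ring (of a potentially crystalline lifting ring, at places above $p$).

### 1.1. What was known

Clozel, Harris and Taylor [CHT] proved automorphy lifting theorems in dimension $n$ when $\Gamma=\bar r(G_{F(\zeta_p)})$ is "big". Thorne [Th1, Th2] weakened this to *adequate*, which means:

- $H^1(\Gamma,k)=0$;
- $H^1(\Gamma,M_n(k)/k)=0$;
- the semisimple elements of $\Gamma$ span $M_n(k)$.

Using the classification of finite simple groups, Guralnick, Herzig, Taylor and Thorne [GHTT] proved that absolutely irreducible groups are adequate if $p\ge2(n+1)$. This is the source of that bound in the lifting and potential automorphy theorems of [BLGGT]. Dieulefait and Gee [DG] proved the lifting theorem of [BLGGT] assuming only adequacy. Guralnick, Herzig and Tiep [GHT1, GHT2] determined the inadequate groups with $n\le p$.

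Each of the three conditions can fail for an irreducible group [Gu, GHT1, GHT2]. For example, $\mathrm{SL}_2(\mathbb F_p)$ has inadequate representations of dimension $(p\pm1)/2$.

Lifting theorems for inadequate images were known in special situations. Khare and Thorne [KT] treat an exceptional case with $n=2$ and $p=5$, together with a restricted case with $n=4$, and raise the question of higher dimensions. There are also theorems that allow residual reducibility. These concern $n=2$ (see [Pan, DT] and their references), or ordinary representations with a Steinberg place and further conditions on the image [ANT].

### 1.2. What is new

Our only hypothesis on the residual image is

> **(TW)** $\bar r|_{G_{F(\zeta_{p^\infty})}}$ is absolutely irreducible.

Adequacy implies (TW), because an adequate group has no quotient of order $p$. If $p\nmid n$, then (TW) is simply irreducibility over $F(\zeta_p)$ (Lemma 1.1).

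In Theorems A, B and C, $F$ is an imaginary CM field with maximal totally real subfield $F^+$. We identify a polarized representation with an extension of it to $G_{F^+}\to\mathcal G_n$, where $\mathcal G_n$ is the group of [CHT].

The finiteness statements use the following notation. Let $S$ be a finite set of finite places of $F^+$ that split in $F$, including those above $p$, and choose $\tilde v\mid v$ for each $v\in S$. For $v\nmid p$, let $\mathcal C_v$ be a component of the generic fibre of the lifting ring of $\bar r|_{G_{F_{\tilde v}}}$. For $v\mid p$, let it be a component of a crystalline lifting ring of regular weight. Then $R(\mu,\mathcal C)$ denotes the universal ring for deformations of $\bar r$ with multiplier $\mu$, unramified outside $S$, and of type $\mathcal C_v$ at each $v\in S$ [BLGGT, §1.5].

**Theorem A (minimal case).** *Let $(r_0,\mu_0)$ be automorphic and potentially crystalline above $p$, with reduction $(\bar r,\bar\mu)$ satisfying (TW).*

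1. *Let $(r,\mu)$ be a polarized lift of $(\bar r,\bar\mu)$ with $r_0|_{G_{F_w}}\sim r|_{G_{F_w}}$ for all finite places $w$. Then $(r,\mu)$ is automorphic.*
2. *If $r_0$ is a point of $R(\mu_0,\mathcal C)$, then this ring is finite over $\mathcal O$.*

**Theorem B (ordinary case).** *Suppose that $\zeta_p\notin F$, and that $(\bar r,\bar\mu)$ is ordinarily automorphic and satisfies (TW).*

1. *Every regular algebraic, ordinary, polarized lift of $(\bar r,\bar\mu)$ is ordinarily automorphic.*
2. *If $\mu$ is de Rham and $\mathcal C_v$ consists of ordinary representations for all $v\mid p$, then $R(\mu,\mathcal C)$ is finite over $\mathcal O$.*

**Theorem C (potentially diagonalizable case).** *Suppose that $\zeta_p\notin F$. Let $(r,\mu)$ be regular algebraic, polarized, and potentially diagonalizable above $p$. Suppose that $\bar r$ satisfies (TW), and that $(\bar r,\bar\mu)$ is ordinarily or potentially diagonalizably automorphic. Then $(r,\mu)$ is automorphic.*

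**Corollary D (potential automorphy).** *Let $F$ be totally real. Let $r:G_F\to\mathrm{GL}_n(\overline{\mathbb Q}_p)$ be symplectic with totally odd multiplier, or orthogonal with totally even multiplier. Suppose that $r$ is potentially diagonalizable with regular Hodge–Tate weights above $p$, and that $\bar r$ satisfies (TW). Then $r$ becomes automorphic over a finite totally real Galois extension of $F$.*

No relation between $p$ and $n$ is imposed, and the classification of finite simple groups is not used. We do not treat $p=2$ or representations without a polarization.

### 1.3. The method

At a usual Taylor–Wiles prime, ramification is allowed on a generalized eigenspace of Frobenius. This sees only the semisimple part of Frobenius, which is why adequacy is needed. We impose instead the condition
$$\rho(\sigma)=1+a\,\rho(\phi),\qquad a\text{ a scalar},\tag{1}$$
where $\phi$ lifts Frobenius and $\sigma$ generates tame inertia. Under (TW), such primes always kill the relevant dual Selmer classes (§2).

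The difficulty is that (1) does not correspond to a level structure. As the norm $q$ of the prime tends $p$-adically to $1$, the tame Hecke algebra degenerates to a group algebra. It then contains diamond operators $1+y_i$, translations $X_i$, and the symmetric group. We impose the relations $y_i=aX_i$ and take invariants under the symmetric group. We prove that the result is a finite free deformation, over the ring of power series in $a$, of the forms of the original level, and that (1) holds on it (§§3–5). The variables $a$ then play the role of the diamond operators.

Sections 6 and 7 deduce the theorems by the methods of Kisin, Taylor [Ta], Geraghty [Ge] and [BLGGT]. Lemma 2.1 is the infinitesimal form of a lemma of Carayol [Car]. Patching by ultraproducts is due to Scholze [Sch], and was applied to modules of unbounded rank by Pan [Pan] and Newton–Thorne [NT]. The degeneration of the Iwahori–Hecke algebra at $q\equiv1$ is used in [CHT] and [NT].

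We record how (TW) behaves under base change. Choose $m$ with $F(\zeta_{p^m})\ne F(\zeta_p)$, and put $F^{\rm av}=\bar F^{\ker\bar r}(\zeta_{p^m})$.

**Lemma 1.1.** *Condition (TW) is equivalent to absolute irreducibility over $F(\zeta_{p^m})$, and, if $p\nmid n$, to absolute irreducibility over $F(\zeta_p)$. It is preserved by finite extensions $F'/F$ linearly disjoint from $F^{\rm av}$.*

*Proof.* Suppose $\bar r$ is irreducible over $F(\zeta_p)$ but not over $F(\zeta_{p^\infty})$. The Galois group between these fields is $\mathbb Z_p$. By Clifford theory for a cyclic quotient, $\bar r|_{G_{F(\zeta_p)}}$ is induced from a nontrivial layer of this tower. So $p\mid n$, and $\bar r$ is reducible over the first layer. This proves the equivalences. For the last claim, note that $F'(\zeta_{p^m})\ne F'(\zeta_p)$ and $\bar r(G_{F'(\zeta_{p^m})})=\bar r(G_{F(\zeta_{p^m})})$. ∎

## 2. Auxiliary primes

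**Lemma 2.1.** *Let $\rho:\Gamma\to\mathrm{GL}_n(k)$ be absolutely irreducible, and let $c\in Z^1(\Gamma,\operatorname{ad}\rho)$. If $\operatorname{tr}(c(\gamma)\rho(\gamma))=0$ for all $\gamma\in\Gamma$, then $c$ is a coboundary.*

*Proof.* Extend $\rho$ and $d(\gamma)=c(\gamma)\rho(\gamma)$ linearly to $k[\Gamma]$. Then $d(xy)=d(x)\rho(y)+\rho(x)d(y)$ and $\operatorname{tr}\circ\, d=0$. By Burnside's theorem, $\rho(k[\Gamma])=M_n(k)$.

If $\rho(x)=0$, then $\operatorname{tr}(d(x)\rho(y))=\operatorname{tr}d(xy)=0$ for all $y$, so $d(x)=0$. Thus $d$ descends to a derivation of $M_n(k)$. Every such derivation is inner, so $c$ is a coboundary. ∎

Assume now that $F/F^+$ is unramified at all finite places. Let $\bar r:G_{F^+,S}\to\mathcal G_n(k)$ satisfy (TW), and fix a totally odd lift $\mu$ of its multiplier. Write $\operatorname{ad}=\operatorname{ad}\bar r$.

Fix local deformation problems at the places of $S$, with rings $R_v$, and put $R^{\rm loc}=\widehat\bigotimes_{v\in S}R_v$. As in [Ge], we allow deformations to algebras over a complete local coefficient ring $\Lambda$, in which case $R^{\rm loc}$ is a $\Lambda$-algebra. Let $R$ be the universal deformation ring.

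Let $Q$ be a finite set of places $v\notin S$ that split in $F$ and have norm $q_v\equiv1\bmod p$. For each one choose:

- a place $\tilde v\mid v$;
- a lift $\phi_v\in G_{F_{\tilde v}}$ of geometric Frobenius;
- an element $\sigma_v$ of inertia that generates its maximal pro-$p$ quotient.

Let $R'_Q$ be the deformation ring in which arbitrary ramification at $Q$ is also allowed. Choose a representative $r^{\rm univ}$ of its universal deformation, and define $n\times n$ matrices
$$Y_v=r^{\rm univ}(\sigma_v)-1,\qquad \Phi_v=r^{\rm univ}(\phi_v).$$
Let $\alpha_v$ be the $(1,1)$ entry of $Y_v\Phi_v^{-1}$. Let $R_Q$ be the quotient of $R'_Q$ by the entries of the matrices $Y_v-\alpha_v\Phi_v$. It classifies the deformations that satisfy (1) at $Q$, and $R_Q/(\alpha_v:v\in Q)=R$.

The corresponding ring with framings at $S$ is $R_Q[[z]]$, where $z$ denotes $n^2|S|$ variables [CHT, Prop. 2.2.9]. It is an $R^{\rm loc}$-algebra.

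**Proposition 2.2.** *There is an integer $t$ with the following property. For each $N\ge1$ there is a set $Q_N$ of $t$ places as above, all with $q_v\equiv1\bmod p^N$, such that $R_{Q_N}[[z]]$ is topologically generated over $R^{\rm loc}$ by*
$$g=t-[F^+:\mathbb Q]\,n(n-1)/2$$
*elements.*

*Proof.* Let $v\in Q$. Since $q_v\equiv1\bmod p$, evaluation at $\sigma_v$ identifies $H^1(F_{\tilde v},\operatorname{ad})/H^1_{\rm ur}$ with the centralizer of $\bar r(\phi_v)$ in $M_n(k)$. The tangent space $\mathcal L_v$ of condition (1) is the preimage of the line $k\,\bar r(\phi_v)$. Hence
$$\dim\mathcal L_v=h^0(F_{\tilde v},\operatorname{ad})+1.$$
Up to a unit, the Tate pairing of a class $c'$ with an unramified class $c\in H^1(F_{\tilde v},\operatorname{ad}(1))$ is $\operatorname{tr}(c'(\sigma_v)c(\phi_v))$. So $\mathcal L_v^\perp$ consists of the unramified classes with $\operatorname{tr}(c(\phi_v)\bar r(\phi_v))=0$.

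For $\gamma\in G_{F(\zeta_p)}$, the formula $\lambda_\gamma(c)=\operatorname{tr}(c(\gamma)\bar r(\gamma))$ vanishes on coboundaries. It therefore defines a linear form on the finite-dimensional space $V=H^1(G_{F^+,S},\operatorname{ad}(1))$. Take the local conditions $\mathcal L_v$ at $Q$ and $0$ at $S$. The dual Selmer group is then
$$V_Q=\bigcap_{v\in Q}\ker\lambda_{\phi_v}\subset V.$$

The tangent space of $R_Q[[z]]$ relative to $R^{\rm loc}$ has dimension
$$h^1_{\mathcal L}(\operatorname{ad})+\sum_{v\in S}h^0(F_{\tilde v},\operatorname{ad})-h^0(F^+,\operatorname{ad}).$$
Since $\mu$ is totally odd, $h^0(F^+_v,\operatorname{ad})=n(n-1)/2$ for $v\mid\infty$. By the Greenberg–Wiles formula, the dimension above equals
$$\dim V_Q-h^0(F^+,\operatorname{ad}(1))+|Q|-[F^+:\mathbb Q]\,n(n-1)/2.\tag{2}$$

Put $F_\infty=F(\zeta_{p^\infty})$, and let $V_0\subset V$ be the kernel of restriction to $G_{F_\infty}$. By (TW), the $G_{F_\infty}$-invariants in $\operatorname{ad}(1)$ are the scalars. The group $\mathrm{Gal}(F_\infty/F^+)$ is the product of $\mathbb Z_p$ and a finite group of order prime to $p$. By inflation–restriction, $\dim V_0$ is $1$ if this group acts trivially on the scalars in $\operatorname{ad}(1)$, and $0$ otherwise. In both cases $\dim V_0=h^0(F^+,\operatorname{ad}(1))$.

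By Lemma 2.1, $V_0=\bigcap_{\gamma\in G_{F_\infty}}\ker\lambda_\gamma$. Choose $\gamma_1,\dots,\gamma_t\in G_{F_\infty}$ whose linear forms already cut out $V_0$. Take a finite Galois extension of $F$ that contains $\zeta_{p^N}$ and through which $\bar r$ and cocycles representing a basis of $V$ factor. By Chebotarev's theorem we can choose $t$ distinct split places whose elements $\phi_v$ agree with $\gamma_1,\dots,\gamma_t$ on this extension. For this set $Q_N$ we have $V_{Q_N}=V_0$, so (2) equals $g$. ∎

## 3. The Hecke algebra at an auxiliary prime

Let $K=F_{\tilde v}$ have residue field $\kappa$ of order $q\equiv1\bmod p^N$, and let $\phi,\sigma$ be as above. Let $\varpi_K$ and $u\in\mathcal O_K^\times$ correspond to $\phi$ and $\sigma$ under local class field theory. Then $u$ generates the maximal $p$-quotient $\kappa^\times(p)$.

Let $I\subset\mathrm{GL}_n(\mathcal O_K)$ be the upper triangular Iwahori subgroup, and let $I_1$ be the kernel of $I\to\Delta=\kappa^\times(p)^n$. The Hecke algebra $\mathcal H$ of $I_1$ over $\mathcal O$ has the basis
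$$T_w=[I_1wI_1],\qquad w\in\widetilde W=(\Delta\times\mathbb Z^n)\rtimes\mathfrak S_n.$$
Here $\mathbb Z^n$ is represented by diagonal matrices of powers of $\varpi_K$, and $\mathfrak S_n$ by permutation matrices. Let $s_i=(i,i+1)$. With the nontrivial entry in position $i$, put
$$y_i=T_{\operatorname{diag}(1,\dots,u,\dots,1)}-1,\qquad X_i=T_{\operatorname{diag}(1,\dots,\varpi_K,\dots,1)}.$$

We use the standard relations [Vi]. First, $T_wT_{w'}=T_{ww'}$ when lengths add. Second,
$$T_{s_i}^2=q+T_{s_i}\nu_i,\qquad \nu_i=\sum_{x\in\kappa^\times}T_{\operatorname{diag}(1,\dots,x,-x^{-1},\dots,1)},$$
with $x$ in position $i$. Note that $-1$ is trivial in $\kappa^\times(p)$. Let $\mathfrak n=(\varpi,y_1,\dots,y_n)$ be the maximal ideal of $\mathcal O[\Delta]$.

**Lemma 3.1.**

1. *On an $\mathcal H$-module killed by $\mathfrak n^N$, the map $w\mapsto T_w$ is an action of the group $\widetilde W$.*
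2. *In a smooth $k$-representation of $\mathrm{GL}_n(K)$, an $I$-fixed vector is fixed by all $T_{s_i}$ if and only if it is fixed by $\mathrm{GL}_n(\mathcal O_K)$.*

*Proof.* (1) Let $p^e=|\kappa^\times(p)|$, so $e\ge N$, and let $\delta=(1+y_i)/(1+y_{i+1})$. Then $\nu_i$ is an integer multiple of
$$\sum_{j=0}^{p^e-1}\delta^j=\prod_{j=0}^{e-1}\bigl(1+\delta^{p^j}+\dots+\delta^{(p-1)p^j}\bigr)\in\mathfrak n^e.$$
Also $q-1\in\mathfrak n^N$. So $T_{s_i}^2$ acts as $1$. It follows that $T_{s_i}T_w$ acts as $T_{s_iw}$ for every $w$, whether the length goes up or down. The $s_i$ and the elements of length zero generate $\widetilde W$, which proves (1).

(2) If $T_{s_i}m=m$, then $2m=(1+T_{s_i})m$ is the trace of $m$ to the parahoric subgroup $I\cup Is_iI$. Since $p$ is odd, $m$ is fixed by that subgroup. These subgroups generate $\mathrm{GL}_n(\mathcal O_K)$. Conversely, $T_{s_i}$ acts on spherical vectors by $q$, which is $1$ in $k$. ∎

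Given an $n\times n$ matrix $Y$ whose entries commute with the $y_j$, put
$$E_i=\prod_{j\ne i}(Y-y_j),\qquad D_i=\prod_{j\ne i}(y_i-y_j).\tag{3}$$

**Lemma 3.2.** *Let $\pi$ be an irreducible smooth $\overline{\mathbb Q}_p$-representation of $\mathrm{GL}_n(K)$. Let $\rho:G_K\to\mathrm{GL}_n(\overline{\mathbb Q}_p)$ satisfy*
$$\mathrm{WD}(\rho)^{F\text{-ss}}\cong\operatorname{rec}(\pi\otimes|\det|^{(1-n)/2}).\tag{4}$$
*Put $Y=\rho(\sigma)-1$ and $\Phi=\rho(\phi)$. Let $\eta=(\eta_1,\dots,\eta_n)$ be a character of $\Delta$, and let $\pi^\eta\subset\pi^{I_1}$ be its eigenspace. Then on $\pi^\eta\otimes\overline{\mathbb Q}_p^{\,n}$:*

- *(a) $(Y-y_1)E_1=0$;*
- *(b) $D_1(\Phi-X_1)E_1=0$;*
- *(c) if $\eta_1=\eta_2$, then $E_1(1+T_{s_1})=0$.*

*Proof.* We may assume $\pi^\eta\ne0$. Let $J(\pi)$ be the normalized Jacquet module for the upper triangular Borel subgroup. The $T_w$ are invertible, so Jacquet's lemma [Cas, §4.1] identifies $\pi^\eta$ with the $\eta$-eigenspace of $(\mathcal O_K^\times)^n$ in $J(\pi)$. Under this identification, $X_1$ acts as $q^{(n-1)/2}\operatorname{diag}(\varpi_K,1,\dots,1)$.

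Thus $\pi$ is a subquotient of a normalized principal series $\psi_1\times\dots\times\psi_n$ with $\psi_i|_{\mathcal O_K^\times}=\eta_i$. By (4), the semisimplification of $\rho$ is the sum of the characters corresponding to $\psi_i|\cdot|^{(1-n)/2}$. So $\rho(\sigma)$ has eigenvalues $\eta_i(u)$, and (a) is the Cayley–Hamilton theorem. Note that $\eta_i(u)=\eta_j(u)$ only if $\eta_i=\eta_j$. The generalized eigenspaces of $\rho(\sigma)$ are therefore subrepresentations of $\rho$.

For (b), we may assume that $\eta_1\ne\eta_j$ for all $j>1$, since otherwise $D_1=0$. Then $E_1$ maps into the $\eta_1(u)$-eigenline of $\rho(\sigma)$, on which $\Phi$ acts by $q^{(n-1)/2}\psi_1(\varpi_K)$.

By the geometric lemma [BZ], the Jacquet module of $\psi_1\times\dots\times\psi_n$ for $\mathrm{GL}_1\times\mathrm{GL}_{n-1}$ has $n$ graded pieces, on which $\mathrm{GL}_1$ acts by $\psi_1,\dots,\psi_n$. Only one of these characters restricts to $\eta_1$. So $\mathrm{GL}_1$ acts by the scalar character $\psi_1$ on the whole $\eta_1$-eigenspace of $\mathcal O_K^\times$. By exactness and transitivity of Jacquet functors, the same holds in $J(\pi)$. Hence $X_1$ acts on $\pi^\eta$ by the scalar $q^{(n-1)/2}\psi_1(\varpi_K)$. This proves (b).

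For (c), suppose that $E_1\ne0$. We show that $1+T_{s_1}$ kills $\pi^\eta$. Let $d\ge2$ be the multiplicity of $\eta_1$ in $\eta$. The operator $E_1$ kills the other generalized eigenspaces of $\rho(\sigma)$, and it contains the factor $(\rho(\sigma)-\eta_1(u))^{d-1}$. So $\rho(\sigma)$ has a Jordan block of size $d$ with eigenvalue $\eta_1(u)$. By (4), $\pi$ is a subquotient of $\mathrm{St}_d(\psi)\times\pi'$. Here $\psi$ extends $\eta_1$, and no character in the cuspidal support of $\pi'$ extends $\eta_1$.

Suppose that $m'=(1+T_{s_1})m\ne0$ for some $m\in\pi^\eta$. The character $\eta$ extends to $I\cup Is_1I$, using $\eta_1\circ\det$ on the $\mathrm{GL}_2$ block, and $m'$ is an eigenvector for this extension. Its image in $J(\pi)$ is nonzero. So its image in the Jacquet module for $\mathrm{GL}_2\times\mathrm{GL}_1^{n-2}$ is nonzero.

That module therefore has an irreducible subquotient whose $\mathrm{GL}_2$-factor $\tau$ contains the character $\eta_1\circ\det$ of $\mathrm{GL}_2(\mathcal O_K)$. Both characters in the cuspidal support of $\tau$ extend $\eta_1$. By the geometric lemma, $\tau$ comes from a Jacquet module of $\mathrm{St}_d(\psi)$, so it is a twist of the Steinberg representation. But such a twist contains no character of $\mathrm{GL}_2(\mathcal O_K)$. This contradiction proves (c). ∎

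## 4. A flat deformation of the spherical vectors

This section is pure algebra. Call a module over a complete Noetherian local ring *topologically free* if it is the completion of a free module, of any rank, at the maximal ideal $\mathfrak m$. We use three elementary facts about such modules.

- Any lift of a basis modulo $\mathfrak m$ is a topological basis.
- A map between them that is injective modulo $\mathfrak m$ has a left inverse. Indeed, lift a left inverse modulo $\mathfrak m$. The composite is congruent to the identity, hence invertible.
- The topologically free $\Lambda[[y]]$-modules are the modules $M_0[[y]]$ with $M_0$ topologically free over $\Lambda$.

Let $\Lambda$ be a complete Noetherian local flat $\mathcal O$-algebra with residue field $k$. Put
$$A=\Lambda[[y_{v,i}:1\le v\le t,\ 1\le i\le n]],\qquad B=\Lambda[[a_1,\dots,a_t]],\qquad W=\mathfrak S_n^{\,t}.$$
The group $W$ acts on $A$ by permuting the variables. Let $s_v$ be the transposition $(1\,2)$ in the $v$-th factor. We write $(y)$ and $(a)$ for the ideals generated by the variables.

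Let $M$ be a topologically free $A$-module equipped with:

- a semilinear action of $W$;
- commuting $A$-linear operators $X_{v,i}$, which $W$ permutes in the same way as the $y_{v,i}$;
- an action of a commutative $\Lambda$-algebra $\mathbf R$, commuting with $A$, $W$ and the $X_{v,i}$.

Let $Y_v,\Phi_v\in M_n(\mathbf R)$. These matrices act on $M^n$. Define $E_{v,i}$ and $D_{v,i}$ by (3).

**Proposition 4.1.** *Assume the following, for every $v$.*

- *(a) $(Y_v-y_{v,1})E_{v,1}=0$ on $M^n$.*
- *(b) $D_{v,1}(\Phi_v-X_{v,1})E_{v,1}=0$ on $M^n$.*
- *(c) $E_{v,1}(1+s_v)M^n\subset(y_{v,1}-y_{v,2})M^n$.*
- *(d) There are a finite free $\Lambda$-module $H$ and a $\Lambda$-linear map $H\to(M/(y)M)^W$ that induces an isomorphism $H/\mathfrak m_\Lambda H\cong(M/\mathfrak m_AM)^W$.*

*Put $f_{v,i}=y_{v,i}-a_vX_{v,i}$, and define*
$$C=M[[a]]\Big/\sum_{v,i}f_{v,i}M[[a]],\qquad L=C^W.$$
*Then:*

1. *$L$ is finite free over $B$, and $L/\mathfrak bL=(C/\mathfrak bC)^W$ for every ideal $\mathfrak b\subset B$. The map in (d) is an isomorphism $H\cong L/(a)L$.*
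2. *$Y_v=a_v\Phi_v$ on $L^n$ for every $v$.*

*Proof.* **Step 1: $C$ is topologically free over $B$.** Write $M=M_0[[y]]$. We show that $M_0[[a]]\to C$ is bijective. Let $\iota,\iota'$ range over the pairs $(v,i)$. By the *order* of an element of $M[[a]]$ we mean its order of vanishing in the variables $a$.

An element of order at least $e$ can be written as $m_0+\sum y_\iota m_\iota$, where $m_0\in M_0[[a]]$, and $m_0$ and the $m_\iota$ have order at least $e$. It differs from $m_0+\sum f_\iota m_\iota$ by an element of order at least $e+1$. Iterating proves surjectivity.

Now suppose that $m_0=\sum f_\iota m_\iota$ lies in $M_0[[a]]$, and that all $m_\iota$ have order at least $e$. Let $m_\iota^{(e)}$ be the part of degree $e$. Since $M_0\cap(y)M=0$, we have $\sum y_\iota m_\iota^{(e)}=0$. The sequence $y$ is $M$-regular, so $m_\iota^{(e)}=\sum_{\iota'}y_{\iota'}b_{\iota\iota'}$ for an alternating matrix $(b_{\iota\iota'})$ of elements of degree $e$.

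Replace each $m_\iota$ by $m_\iota-\sum_{\iota'}f_{\iota'}b_{\iota\iota'}$. This does not change $m_0$, because the $f_\iota$ commute. The new $m_\iota$ have order at least $e+1$. By induction $m_0=0$, which proves injectivity.

**Step 2: proof of (1).** The group $W$ acts $B$-linearly on $C$, and $C/(a)C=M/(y)M$. Define
$$\partial:C\to\bigoplus_{w\in W}C,\qquad\partial x=(wx-x)_w.$$
Lift the image of a basis of $H$ to elements $m_1,\dots,m_h\in M$, and let $c_i$ be their images in $C$. By (d) we can write $C=\bigl(\bigoplus Bc_i\bigr)\oplus C_2$, where $C_2$ is topologically free and $\partial|_{C_2}$ is injective modulo $\mathfrak m_B$. Let $\lambda$ be a left inverse of $\partial|_{C_2}$.

Then $\lambda\partial$ is a projection of $C$ onto $C_2$. Its kernel $C_1$ contains $L$ and is free on the elements $c_i'=c_i-\lambda\partial c_i$. Since $\partial c_i\equiv0$ modulo $(a)$, we have $c_i'\equiv c_i$ modulo $(a)$.

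The elements $e_i=\sum_{w\in W}wc_i$ lie in $L\subset C_1$, and $e_i\equiv|W|c'_i$ modulo $(a)$. Let $\beta\in B$ be the determinant of the $e_i$ with respect to the basis $c_i'$. Then
$$\beta C_1\subset\textstyle\sum_iBe_i.\tag{5}$$
The constant term of $\beta$ is $|W|^h$, and $M_0$ has no $p$-torsion. By looking at terms of lowest degree, we see that $\beta$ is injective on $C\cong M_0[[a]]$.

By (5), $\beta\,\partial C_1=0$. Hence $\partial C_1=0$ and $L=C_1$. So $\partial$ is zero on $C_1$ and split injective on $C_2$. Both properties persist modulo any ideal $\mathfrak b$, and (1) follows.

**Step 3: proof of (2).** Fix $v$ and omit it from the notation. Let $m\in(M^W)^n$. Conjugating (c) by $W$, and using that $2$ is a unit, we obtain
$$E_im\in(y_i-y_j)M^n\quad\text{for all }j\ne i.$$
For fixed $i$, the differences $y_i-y_j$ are part of a system of power series variables for $M=M_0[[y]]$. An element divisible by each of them is divisible by their product. So $E_im=D_im^{(i)}$ for a unique $m^{(i)}\in M^n$.

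Conjugate (a) and (b) by $W$, and cancel the injective operator $D_i$. This gives
$$Ym^{(i)}=y_im^{(i)},\qquad\Phi m^{(i)}=X_im^{(i)}.$$
The Lagrange interpolation identity $\sum_iE_i/D_i=1$ becomes a polynomial identity after multiplication by $\prod_{i<j}(y_i-y_j)$, and this product is injective on $M$. Hence $m=\sum_im^{(i)}$. Therefore
$$(Y-a\Phi)m=\sum_i(y_i-aX_i)\,m^{(i)},$$
and the right side is zero in $C^n$.

Thus $Y-a\Phi$ kills the image of $(M^W)^n$ in $L^n$. The $e_i$ lie in the image of $M^W$, so by (5) it kills $\beta L^n$. Since $\beta$ is injective on $L$, it kills $L^n$. ∎

## 5. Patching

### 5.1. The standard setting

Assume that $F/F^+$ is unramified at all finite places and that $4\mid[F^+:\mathbb Q]$. Let $\pi_0$ be a regular algebraic, conjugate self-dual, cuspidal representation of $\mathrm{GL}_n(\mathbb A_F)$. Let $r_0$ be its Galois representation, with multiplier $\epsilon^{1-n}\delta_{F/F^+}^n$, and assume that $\bar r=\bar r_0$ satisfies (TW).

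Let $S=S_p\sqcup S'\sqcup\{v_0\}$ be a finite set of split places. Here $S_p$ is the set of places above $p$, and $\pi_0$ is unramified outside $S_p\cup S'$.

Let $G/F^+$ be the definite unitary group in $n$ variables that is quasi-split at all finite places. We use levels $U=\prod U_v$ that are hyperspecial outside $S$, with $U_{v_0}$ a torsion-free open subgroup of $\mathrm{GL}_n(\mathcal O_{F_{\tilde v_0}})$.

For $v\nmid p$, let $R_v^{\rm fl}$ be the maximal reduced $p$-torsion-free quotient of the lifting ring. We take $R_{v_0}=R^{\rm fl}_{v_0}$. There are two cases.

**(Min)** Here $\pi_0$ is unramified above $p$, and we put $\Lambda=\Lambda_N=\mathcal O$.

- For $v\mid p$, the group $U_v$ is maximal, and $R_v$ is the crystalline lifting ring of the weight of $r_0$.
- For $v\in S'$, the group $U_v$ is small enough that $\pi_{0,\tilde v}$ has invariants, and $R_v=R_v^{\rm fl}$.

We use $\mathcal O$-valued algebraic modular forms on $G$ of the weight of $\pi_0$.

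**(Ord)** Here $\pi_0$ is $\imath$-ordinary, $\bar r$ is trivial at the places of $S_p\cup S'$, and $q_{v_0}\not\equiv1\bmod p$. Let $\Lambda$ be the completed group algebra of $\prod_{v\mid p}(1+\mathfrak p_{\tilde v})^n$.

- For $v\mid p$, we assume $[F_{\tilde v}:\mathbb Q_p]>n(n-1)/2+1$, and $R_v$ is Geraghty's ordinary lifting ring of variable weight [Th1, Thm. 3.10].
- For $v\in S'$, we assume that $\pi_{0,\tilde v}$ has Iwahori-fixed vectors and that the $p$-part of $q_v-1$ is at least $n$. We take $U_v$ to be the Iwahori subgroup, with a character $\chi_v=(\chi_{v,1},\dots,\chi_{v,n})$ of $p$-power order. The ring $R_v$ is Taylor's ring $R_v^{\chi_v}$, on which $\chi_v$ prescribes the characteristic polynomials of inertia [Th1, Prop. 3.16].

At stage $N$ we use ordinary forms of weight $0$ and character $\chi=(\chi_v)$. The level at $v\mid p$ is the group of matrices that are upper triangular unipotent modulo $\mathfrak p_{\tilde v}^N$. We let $\Lambda_N$ be the group algebra of the diamond operators $\prod_{v\mid p}\bigl((1+\mathfrak p_{\tilde v})/(1+\mathfrak p_{\tilde v}^N)\bigr)^n$. It is a quotient of $\Lambda$, normalized as in [Ge], and $\Lambda=\varprojlim\Lambda_N$.

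In both cases, let $H_N$ be this space of forms, localized at the maximal ideal of the unramified Hecke algebra defined by $\bar r$. Let $M_N$ be the same space with level $I_1$ at the places of the set $Q_N$ of Proposition 2.2. Put $\Delta_N=\prod_{v\in Q_N}\Delta_v$.

We use the following known facts; see [CHT, §§3.3–3.4], [Ge, §§2–4] and [Th1, §§3, 6, 8]. They require no hypothesis on the image of $\bar r$ beyond absolute irreducibility.

**(S1)** For each minimal prime $\mathfrak q$ of $\Lambda$, the ring $\Lambda/\mathfrak q$ is a power series ring over $\mathcal O$, and
$$\dim R^{\rm loc}/\mathfrak q=\dim\Lambda+n^2|S|+[F^+:\mathbb Q]\,n(n-1)/2.$$

**(S2)** Because $U_{v_0}$ is torsion-free, the spaces of forms commute with reduction modulo $\varpi$, and $M_N$ is finite free over $\Lambda_N[\Delta_N]$. For each of these groups of diamond operators, the trace identifies the coinvariants with the invariants, which are the forms of the corresponding larger level subgroup.

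**(S3)** The $\Lambda$-algebras $R'_{Q_N}$ and $R$ act compatibly on $M_N$ and $H_N$, through the Hecke algebras. The space $M_N\otimes\overline{\mathbb Q}_p$ is a direct sum of modules $\bigotimes_{v\in Q_N}\pi_{\tilde v}^{I_1}$. On each summand, $R'_{Q_N}$ acts through a point whose Galois representation satisfies (4) at every $v\in Q_N$. This uses Labesse's base change [La] and the local-global compatibility of Caraiani [Ca].

**(S4)** The module $H=\varprojlim H_N$ is finite free over $\Lambda$, and $H\otimes_\Lambda\Lambda_N=H_N$. The representation $r_0$ defines a point of $\operatorname{Supp}_RH$, taking $\chi=1$ in case (Ord). In case (Min), every $\overline{\mathbb Q}_p$-point of $\operatorname{Supp}_RH$ is automorphic. In case (Ord), every such point of dominant locally algebraic weight is ordinarily automorphic.

**(S5)** In case (Ord), all these rings, modules and actions are independent of $\chi$ modulo $\varpi$.

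### 5.2. The patched module

Let $t$ and $g$ be as in Proposition 2.2, let $A$, $B$, $W$ be as in §4, and put $P=R^{\rm loc}[[x_1,\dots,x_g]]$.

**Theorem 5.1.** *There are a complete Noetherian local $B$-algebra $R_\infty$ and an $R_\infty$-module $L$ such that:*

1. *$L$ is finite free over $B$;*
2. *$R_\infty/(a)=R$, and $L/(a)L=H$ as $R$-modules;*
3. *there is a surjection of $\Lambda$-algebras $P\to R_\infty[[z]]$, compatible with $R^{\rm loc}\to R[[z]]$.*

*In case (Ord), for two choices of $\chi$, these data can be chosen to agree modulo $\varpi$.*

*Proof.* **The module $M$.** Number the places of each $Q_N$ from $1$ to $t$, so that $M_N$ becomes an $A$-module. By (S2), for fixed $j$ and all large $N$, the module $M_N/\mathfrak m_A^j$ is free over the finite ring $A/\mathfrak m_A^j$. Its rank need not be bounded as $N$ varies. Fix a nonprincipal ultrafilter $\mathcal U$ on the positive integers, and put
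$$M=\varprojlim_j\prod_{\mathcal U}M_N/\mathfrak m_A^jM_N,\qquad\mathbf R=\prod_{\mathcal U}R'_{Q_N}.$$

Over a finite local ring, an ultraproduct of free modules is flat, hence free. Ultraproducts also commute with reduction modulo ideals of that ring. So $M$ is topologically free over $A$, and $M/\mathfrak m_A^j=\prod_{\mathcal U}M_N/\mathfrak m_A^j$.

By Lemma 3.1(1), the Hecke operators at $Q_N$ give $M$ an action of $W$ and operators $X_{v,i}$ as in §4. The ring $\mathbf R$ acts on $M$ and commutes with them. The matrices of §2 define $Y_v,\Phi_v\in M_n(\mathbf R)$.

**The hypotheses of Proposition 4.1.** The module $M_N$ is $\mathcal O$-torsion-free. By (S3) and Lemma 3.2, identities (a) and (b) hold on $M_N^n$. They therefore hold on $M^n$.

By (S2), the quotient $M_N/(y_{v,1}-y_{v,2})M_N$ is also $\mathcal O$-torsion-free. Over $\overline{\mathbb Q}_p$ it is the sum of the eigenspaces with $\eta_{v,1}=\eta_{v,2}$. Lemma 3.2(c) thus gives
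$$E_{v,1}(1+T_{s_v})M_N^n\subset(y_{v,1}-y_{v,2})M_N^n.$$
Since $(y_{v,1}-y_{v,2})M$ is closed in $M$, hypothesis (c) follows.

For (d), consider the maps
$$H\to H_N\subset M_N^{\Delta_N}\cong M_N/(y)M_N.$$
The last map is the inverse of the trace, and commutes with the $T_w$. Each $T_{s_i}$ at $v$ acts on $H_N$ by $q_v\equiv1\bmod p^N$. In the limit we obtain a map $H\to(M/(y)M)^W$.

By (S2), $M_N/\mathfrak m_A$ is a space of mod $\varpi$ forms with Iwahori level at $Q_N$. The space $H/\mathfrak m_\Lambda=H_N/\mathfrak m_\Lambda$ maps isomorphically onto the subspace of forms that are spherical at $Q_N$. By Lemma 3.1(2), this subspace is $(M_N/\mathfrak m_A)^W$. Taking the ultraproduct proves (d).

Let $L$ be the module given by Proposition 4.1.

**The ring.** Let $(R_N)$ be a sequence of quotients of a fixed power series ring over $\mathcal O$. Then $\varprojlim_j\prod_{\mathcal U}R_N/\mathfrak m_{R_N}^j$ is again a quotient of that power series ring. We call it the limit of the sequence. Taking limits preserves surjections. It commutes with adjoining variables and with dividing by a fixed number of elements.

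The quotient of $R'_{Q_N}$ by the $tn^2$ entries of the $Y_v$ is $R$. So the rings $R'_{Q_N}$ have bounded embedding dimension. Let $R'_\infty$ be their limit, and let $R_\infty$ be the limit of the $R_{Q_N}$. The same bound shows that $R'_\infty$ is the completion of the local ring $\mathbf R$.

Each $L/\mathfrak m_B^jL$ is a finite set, so it is killed by a power of the maximal ideal of $\mathbf R$. Hence the action of $\mathbf R$ on $L$ extends to $R'_\infty$.

By Proposition 4.1(2), the element $\alpha_v$ acts on $L$ as $a_v$, and the entries of $Y_v-\alpha_v\Phi_v$ act as zero. So $L$ is an $R_\infty$-module. Make $R_\infty$ a $B$-algebra by $a_v\mapsto\alpha_v$. Then (1) holds. So does (2), because the maps $H\to M_N/(y)M_N$ are $R'_{Q_N}$-linear. Statement (3) is the limit of the surjections $P\to R_{Q_N}[[z]]$ given by Proposition 2.2.

Finally, consider two choices of $\chi$. Use the same sets $Q_N$ and the same ultrafilter. Choose the representatives $r^{\rm univ}$ and the images of the $x_i$ to agree modulo $\varpi$. By Proposition 4.1(1), $L/\varpi=(C/\varpi)^W$, and this depends only on $M/\varpi$ with its operators. So (S5) gives the last assertion. ∎

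Put $\mathcal M=L[[z]]$. It is a finite $P$-module.

**Corollary 5.2.** *For each minimal prime $\mathfrak q$ of $\Lambda$, the set $\operatorname{Supp}_P\mathcal M\cap\operatorname{Spec}P/\mathfrak q$ is a union of irreducible components of $\operatorname{Spec}P/\mathfrak q$. A prime of $R$ lies in $\operatorname{Supp}H$ if and only if its preimage in $P$ lies in $\operatorname{Supp}\mathcal M$.*

*Proof.* The module $\mathcal M/\mathfrak q$ is finite free over the regular ring $(\Lambda/\mathfrak q)[[a,z]]$, which acts through the quotient $R_\infty[[z]]/\mathfrak q$ of $P$. So its depth over $P$ is at least $\dim\Lambda+t+n^2|S|$. By (S1), this number is $\dim P/\mathfrak q$. Every associated prime of $\mathcal M/\mathfrak q$ is therefore a minimal prime of $P/\mathfrak q$. The second claim follows from $\mathcal M/(a,z)=H$ and Nakayama's lemma. ∎

## 6. Proofs of Theorems A and B

### 6.1. Reduction to the standard setting

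We use the following familiar criterion; compare [BLGGT, Lemma 1.2.3].

**Lemma 6.1.** *Let $R_0$ be a finite local $\mathcal O$-algebra, and let $R_0\to R(\mu,\mathcal C)$ be a local homomorphism of $\mathcal O$-algebras. If the universal deformation has finite image modulo $\mathfrak m_{R_0}$, then $R(\mu,\mathcal C)$ is finite over $\mathcal O$.*

*Proof.* The ring $R(\mu,\mathcal C)$ is topologically generated by traces [CHT, Lemma 2.1.12]. In any integral quotient of $R(\mu,\mathcal C)/\mathfrak m_{R_0}$, the traces are sums of roots of unity, so they lie in $k$. Thus $R(\mu,\mathcal C)/\mathfrak m_{R_0}$ is Artinian. Now apply the topological Nakayama lemma. ∎

The hypothesis on the image holds whenever the map classifies the universal deformation after tensoring with a fixed representation and restricting to an open subgroup. So the finiteness statements may be proved after twisting and base change. Automorphy is also unaffected by algebraic twists and by soluble CM base changes that preserve irreducibility [BLGGT, Lemmas 2.2.1 and 2.2.2].

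Soluble extensions with prescribed completions at finitely many places can be chosen linearly disjoint from $F^{\rm av}$ [CHT, Lemma 4.1.2]. We always choose them in this way. They then preserve (TW), and they preserve the condition $\zeta_p\notin F$.

First make the places above $p$ split in $F/F^+$. Let $(r_0,\mu_0)$ be the given automorphic lift, and let $\mu$ be the multiplier of the lifts under study. Twist $r_0$ by a residually trivial algebraic character so that $\mu_0=\mu$ [BLGGT, Lemma A.2.5].

In Theorem A(1), the character $\mu/\mu_0$ has finite $p$-power order, and we take the twisting character to be its square root of $p$-power order. After a base change this character is unramified everywhere, so the twist does not affect the relations $\sim$.

Now twist everything by one algebraic character, so that $\mu=\epsilon^{1-n}\delta_{F/F^+}^n$. A further base change puts Theorem A in case (Min) and Theorem B in case (Ord). In the latter case we also arrange that the lifts under study are unipotently ramified at $S'$. This is possible for all points of $\mathcal C_v$ at once, since the semisimplified restriction to inertia is constant on a component.

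Finally, choose $v_0$ away from all ramification. In case (Ord) we can take $q_{v_0}\not\equiv1\bmod p$, because $\zeta_p\notin F$. Enlarge $\mathcal O$ so that the components of the local rings and of their special fibres are geometrically irreducible. The components of their completed tensor products are then the products of components [BGHT, Lemma 3.3].

### 6.2. Proof of Theorem A

For each $v\in S$, the point of $\operatorname{Spec}R_v[1/p]$ given by $r_0$ is regular. For $v\mid p$ this is Kisin's theorem [Th1, Thm. 3.5]. For $v\nmid p$ it holds because $\pi_{0,\tilde v}$ is generic [BLGGT, Lemma 1.3.2].

So $r_0$ lies on a unique component $Z$ of $\operatorname{Spec}P$. By (S4) and Corollary 5.2, $Z\subset\operatorname{Supp}\mathcal M$.

Let $R_Z$ be the quotient of $R$ defined by the local components through $r_0$. Corollary 5.2 gives $\operatorname{Spec}R_Z\subset\operatorname{Supp}H$. The representation $r$ is a point of $R_Z$, so it is automorphic. This proves (1).

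The reduced quotient of $R_Z$ is a quotient of the image of $R$ in $\operatorname{End}_{\mathcal O}H$. Since $R_Z$ is Noetherian, it is finite over $\mathcal O$. Lemma 6.1 now gives (2). ∎

### 6.3. Proof of Theorem B

We follow Taylor's argument [Ta]. Apply Theorem 5.1 to the trivial character and to a character $\chi$ whose components $\chi_{v,1},\dots,\chi_{v,n}$ are distinct for each $v\in S'$. For $*\in\{1,\chi\}$ we obtain $P^*$ and $\mathcal M^*$, and these agree modulo $\varpi$.

Put $\mathfrak X^*_{\mathfrak q}=\operatorname{Spec}P^*/\mathfrak q$. Let $\mathfrak Y^*_{\mathfrak q}\subset\mathfrak X^*_{\mathfrak q}$ be the closed subscheme where the lift at $v_0$ is unramified. As a topological space, its special fibre $\overline{\mathfrak Y}$ depends neither on $*$ nor on $\mathfrak q$, since $\mathfrak q$ is nilpotent modulo $\varpi$. By [Th1, Thm. 3.10 and Prop. 3.16] and [BGHT, Lemma 3.3]:

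- **(I)** $\mathfrak Y^\chi_{\mathfrak q}$ is irreducible.
- **(II)** Every component of $\mathfrak Y^1_{\mathfrak q}$ contains a generic point of $\overline{\mathfrak Y}$. Each such point lies on only one component of $\mathfrak Y^1_{\mathfrak q}$.

We also need to control the place $v_0$.

- **(III)** A component of $\mathfrak X^*_{\mathfrak q}$ that contains a generic point of $\overline{\mathfrak Y}$, or the point given by $r_0$, lies in $\mathfrak Y^*_{\mathfrak q}$.

To prove (III), let $\Phi$ and $1+Y$ be the images of Frobenius and of a generator of tame inertia at $v_0$. Let $\mathfrak i$ be the ideal generated by the entries of $Y$, and put $f=\det(\operatorname{Ad}\Phi^{-1}-q_{v_0})$. The relation $\Phi^{-1}(1+Y)\Phi=(1+Y)^{q_{v_0}}$ gives $f\mathfrak i\subset\mathfrak i^2$. By Nakayama's lemma, $\mathfrak X^*_{\mathfrak q}$ and $\mathfrak Y^*_{\mathfrak q}$ agree near every point of $\mathfrak Y^*_{\mathfrak q}$ where $f\ne0$.

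We have $f\ne0$ at $r_0$, because $\pi_{0,\tilde v_0}$ is unramified and generic. Also, $f$ is a nonzero function on $\mathrm{GL}_{n,k}$, since its value at the identity is $(1-q_{v_0})^{n^2}$. On $\overline{\mathfrak Y}$, the entries of $\Phi$ give free power series variables. So $f\ne0$ at every generic point of $\overline{\mathfrak Y}$. This proves (III).

We now apply Corollary 5.2 three times.

First, $r_0$ lies in $\operatorname{Supp}\mathcal M^1$. By (III), this support contains a component of some $\mathfrak Y^1_{\mathfrak q_0}$. By (II), it contains a generic point $\xi$ of $\overline{\mathfrak Y}$.

Second, $\xi\in\operatorname{Supp}\mathcal M^\chi$, because the two modules agree modulo $\varpi$. By (III) and (I), this support contains $\mathfrak Y^\chi_{\mathfrak q_0}$, and hence all of $\overline{\mathfrak Y}$.

Third, it follows that $\overline{\mathfrak Y}\subset\operatorname{Supp}\mathcal M^1$. By (II) and (III), this support contains every component of every $\mathfrak Y^1_{\mathfrak q}$.

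Take the trivial character, and let $R^{\rm ur}$ be the quotient of $R$ that classifies deformations unramified at $v_0$. We have shown that $\operatorname{Spec}R^{\rm ur}\subset\operatorname{Supp}H$. By (S4), this proves (1). It also shows that $R^{\rm ur}$ is finite over $\Lambda$.

For (2), the inertial characters of an ordinary crystalline representation are determined by its Hodge–Tate weights. So the map $R^{\rm ur}\to R(\mu,\mathcal C)$ given by twisting and restriction factors through $R^{\rm ur}\otimes_\Lambda\mathcal O$, for a suitable map $\Lambda\to\mathcal O$. This ring is finite over $\mathcal O$, and Lemma 6.1 applies. ∎

## 7. Proofs of Theorem C and Corollary D

We use Harris's tensor product trick and the Khare–Wintenberger method, as in [BLGGT, §4] and [BLGG].

**Proposition 7.1.** *Let $\bar r$ satisfy (TW) and be trivial at the places above $p$. Let $(r_0,\mu_0)$ be an automorphic lift of $(\bar r,\bar\mu)$, unramified outside $S$. Suppose that $r_0$, $\mu_0$ and $\mu$ are crystalline above $p$, and that:*

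- *for $v\in S$ with $v\nmid p$, the component $\mathcal C_v$ contains $r_0|_{G_{F_{\tilde v}}}$;*
- *for $v\mid p$, there are crystalline characters $\psi_{v,i}$ and $\psi'_{v,i}$ such that $r_0|_{G_{F_{\tilde v}}}\sim\bigoplus_i\psi_{v,i}$, the component $\mathcal C_v$ contains $\bigoplus_i\psi'_{v,i}$, and $\bigoplus_{i,j}\psi_{v,i}\psi'_{v,j}$ has regular Hodge–Tate weights.*

*Then $R(\mu,\mathcal C)$ is finite over $\mathcal O$, and its $\overline{\mathbb Q}_p$-points are automorphic.*

*Proof.* Choose a place $u$ of $F$ that is split over $F^+$ and does not lie above $S$. Choose a cyclic CM extension $K/F$ of degree $n$ that is linearly disjoint from $F^{\rm av}$, and in which $u$ and the places above $S$ split completely [BLGGT, §A.2].

By [BLGGT, Lemma A.2.5] there are characters $\theta,\theta'$ of $G_K$ such that:

- $\bar\theta=\bar\theta'$, $\theta\theta^c=\mu_0|_{G_K}$ and $\theta'\theta'^c=\mu|_{G_K}$;
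- for $v\mid p$, on inertia at the $i$-th place above $\tilde v$, they agree with $\psi_{v,i}$ and $\psi'_{v,i}$ respectively;
- $\bar\theta$ is ramified at exactly one place above $u$.

Let $\Theta$ and $\Theta'$ be their inductions to $G_F$, polarized as in [BLGGT, §1.1].

We claim that $\bar r\otimes\bar\Theta$ satisfies (TW). Over $K(\zeta_{p^\infty})$ it is the sum of the $n$ twists of $\bar r$ by the conjugates of $\bar\theta$. These are irreducible by Lemma 1.1. They are pairwise non-isomorphic, by their ramification above $u$. They are permuted transitively by $G_{F(\zeta_{p^\infty})}$, since $K\cap F(\zeta_{p^\infty})=F$. This proves the claim.

The representation $r_0\otimes\Theta'$ is regular and irreducible. It is automorphic by cyclic base change and automorphic induction [AC].

Choose a soluble CM extension $F'/F$ that preserves (TW) for $\bar r\otimes\bar\Theta$. Choose it so that, over $F'$, the representations $\Theta$ and $\Theta'$ are unramified away from $p$, and $\bar\Theta$ is trivial at the places above $p$.

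Let $v\in S$, let $w\mid\tilde v$ be a place of $F'$, and let $\rho$ be a $\overline{\mathbb Q}_p$-point of $\mathcal C_v$. Then
$$(\rho\otimes\Theta)|_{G_{F'_w}}\sim(r_0\otimes\Theta')|_{G_{F'_w}}.$$
This follows from the formal properties of $\sim$ [BLGGT, §§1.3–1.4]. For $w\mid p$, both sides are connected to $\bigoplus_{i,j}\psi_{v,i}\psi'_{v,j}$. For $w\nmid p$, we have $\rho\sim r_0$ and $\Theta\sim\Theta'$ at $w$.

As in §6.2, the right side lies on a unique component. The ring of $\mathcal C_v$ is reduced and $\mathcal O$-flat, so its $\overline{\mathbb Q}_p$-points detect whether a family lies on that component. Hence tensoring with $\Theta$ and restricting to $F'$ defines a map $R_0\to R(\mu,\mathcal C)$, where $R_0$ is the deformation ring for the components through $(r_0\otimes\Theta')|_{G_{F'}}$. Theorem A(2) and Lemma 6.1 show that $R(\mu,\mathcal C)$ is finite over $\mathcal O$.

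Let $r$ be a $\overline{\mathbb Q}_p$-point of $R(\mu,\mathcal C)$. By Theorem A(1), $r\otimes\Theta=\operatorname{Ind}_{G_K}^{G_F}(r|_{G_K}\otimes\theta)$ is automorphic over $F'$, and hence over $F$. By [BLGGT, Lemma 2.2.4], $r|_{G_K}\otimes\theta$ is automorphic. Untwisting and soluble descent show that $r$ is automorphic. ∎

**Proof of Theorem C.** Let $(r_0,\mu_0)$ be the given automorphic lift. After a soluble base change we may assume:

- all ramification lies above a set $S$ of split places;
- $\bar r$ and $\bar\epsilon$ are trivial at the places above $p$, and $\mu,\mu_0$ are crystalline there;
- at the places above $p$, the representation $r$ is crystalline and connected to a sum of characters;
- the same holds for $r_0$, if it is potentially diagonalizable.

Choose an integer $b$ larger than every difference of two Hodge–Tate weights of $r$ or of $r_0$. For $v\mid p$, let $\mathcal C_v^{\rm ord}$ be the crystalline component containing $1\oplus\epsilon^{-b}\oplus\dots\oplus\epsilon^{-(n-1)b}$. All its points are ordinary [Ge, §3.3].

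By (TW) and the assumption $\zeta_p\notin F$, we have $H^0(F^+,\operatorname{ad}(1))=0$. So every ring $R(\mu,\mathcal C)$ has dimension at least $1$ [BLGGT, Prop. 1.5.1]. If such a ring is finite over $\mathcal O$, it therefore has a $\overline{\mathbb Q}_p$-point.

Suppose first that $r_0$ is potentially diagonalizable. Take $\mathcal C_v^{\rm ord}$ above $p$, and the components through $r_0$ elsewhere. Proposition 7.1 gives an automorphic lift of $\bar r$ that is ordinary and crystalline. Such a lift is ordinarily automorphic [BLGGT, §2.1]. So in either case $(\bar r,\bar\mu)$ is ordinarily automorphic.

Now take $\mathcal C_v^{\rm ord}$ above $p$, and components through $r$ elsewhere. By Theorem B(2), the resulting ring has a $\overline{\mathbb Q}_p$-point $r_1$. By Theorem B(1), $r_1$ is automorphic.

Finally, apply Proposition 7.1 with $r_1$ in place of $r_0$. Use the same components away from $p$, and the components through $r$ above $p$. The choice of $b$ gives the required regularity. We conclude that $r$ is automorphic. ∎

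**Proof of Corollary D.** Let $\mu$ be the multiplier of $r$. Choose a CM quadratic extension $K/F$, split above $p$ and linearly disjoint from $F^{\rm av}$. By [BLGGT, Lemma A.2.5] there is an algebraic character $\psi$ of $G_K$ such that:

- $\psi\psi^c=\epsilon^{1-2n}\mu^{-1}$;
- $\tilde r=r\otimes\operatorname{Ind}_{G_K}^{G_F}\psi$ has regular Hodge–Tate weights;
- $\bar\psi/\bar\psi^c$ is ramified at some place prime to $p$ where $r$ is unramified.

Then $\tilde r$ is potentially diagonalizable. By the sign hypothesis on $r$, it is symplectic with multiplier $\epsilon^{1-2n}$. Its reduction satisfies (TW), by the argument in Proposition 7.1.

By [BLGGT, Thm. 3.1.2], any representation $G_F\to\mathrm{GSp}_{2n}(\overline{\mathbb F}_p)$ with multiplier $\bar\epsilon^{1-2n}$ becomes ordinarily automorphic over a finite totally real Galois extension $F'$. Moreover, $F'$ can be chosen linearly disjoint from any given finite extension. Apply this to the reduction of $\tilde r$, choosing $F'$ disjoint from $K$ and so that (TW) is preserved.

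Apply Theorem C over a CM quadratic extension of $F'$ that preserves (TW) and does not contain $\zeta_p$. By descent, $\tilde r|_{G_{F'}}$ is automorphic. By [BLGGT, Lemmas 2.2.4, 2.2.1 and 2.2.2], so is $r|_{G_{F'}}$. ∎
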